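# Sharp-interface limits of degenerate Cahn–Hilliard equations: surface diffusion and Hele–Shaw flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the Cahn–Hilliard equation with degenerate mobility converge to the expected geometric flow for as long as that flow is smooth, in every dimension $d\ge2$. For the logarithmic and double-obstacle potentials the limit is surface diffusion. This justifies the formal result of Cahn, Elliott and Novick-Cohen (1996), and in the obstacle case we obtain the optimal rate $O(\varepsilon)$ in $L^1$. For the one-sided mobility $m(u)=u$ the limit is the Hele–Shaw flow, and the energy convergence assumed by Kroemer and Laux becomes a conclusion.

## 1. Introduction and main result

### 1.1 The models

Let $d\ge 2$. We consider
$$\partial_tu+\nabla\cdot j=0,\qquad j=-m(u)\nabla\mu,\qquad \mu=-\varepsilon\Delta u+\varepsilon^{-1}\Psi'(u)\qquad\text{in }D\times(0,T)$$
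in three cases.

* **(S1)** $0\le u\le1$, $W(s)=\frac12s(1-s)$, $m=2W/\varepsilon$, and $\Psi=W+\theta\,[s\log s+(1-s)\log(1-s)]$ with $\theta\ge0$. The case $\theta=0$ is the double-obstacle, or deep quench, model.
* **(S2)** $0\le u\le 1$, $\Psi=W=\frac14s^2(1-s)^2$, and $m=2W/\varepsilon$.
* **(H)** $u\ge0$, $\Psi=W=\frac14s^2(1-s)^2$, and $m(s)=s$.

In (S1) and (S2), $D$ is a smooth bounded domain with no-flux boundary conditions. In (H), $D=\mathbb R^d$. Put
$$e=\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon,\qquad E(u)=\int_De,\qquad \sigma=\int_0^1\sqrt{2W},$$
and let $E^\Psi$ be $E$ with $\Psi$ in place of $W$.

A *smooth flow* is a family $\Omega(t)\Subset D$, $t\in[0,T]$, obtained from a nonempty smooth bounded open set by a smooth isotopy. Its topology is arbitrary. We write $\Gamma=\partial\Omega$ and $\chi=\mathbf 1_\Omega$. The outer normal is $\nu$, the normal velocity is $V$, and $H=\nabla_\Gamma\cdot\nu$. The limit laws are
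$$\begin{aligned}&\text{(S1), (S2):}&&V=\sigma^2\Delta_\Gamma H;\\ &\text{(H):}&&V=-\partial_\nu p,\qquad \Delta p=0\text{ in }\Omega,\qquad p=\sigma H\text{ on }\Gamma.\end{aligned}\tag{1}$$
For local existence see [EMS, ES].

### 1.2 Previous results

For constant mobility, the sharp-interface limit was proved by Alikakos, Bates and Chen [ABC] for smooth flows, and by Chen [Ch] in a varifold sense. For degenerate mobility, weak solutions exist [EG], but their uniqueness and regularity are open; see [CGR].

Cahn, Elliott and Novick-Cohen [CEN] derived surface diffusion from (S1) by formal asymptotics, for $\theta=0$ and for $\theta$ bounded by a positive power of $\varepsilon$. Here $\sigma=\pi/8$, and their coefficient $\pi^2/16$ corresponds to rescaling time by a factor $4$. Formal results for polynomial potentials are in [LMS]. To my knowledge, no convergence proof was known for (S1) or (S2).

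The limit in (H) was derived formally by Glasner [Gl]. Kroemer and Laux [KL1] proved subsequential convergence to a weak Hele–Shaw flow, *assuming* that $\int_0^TE(u_\varepsilon)\,dt$ converges to the time-integrated surface energy of the limit. The anisotropic extension [EP] and the recent Keller–Segel result [JM] make the same kind of assumption.

For the sharp-interface equations themselves, stability principles are proved in [KL2] for surface diffusion and in [FHLS] for the Mullins–Sekerka flow.

### 1.3 Statement

Let $\Pi(s)=\int_0^sm\Psi''$. We use the convention $0/0=0$.

**Definition.** Let $u_0\in H^1\cap L^1(D)$ have finite energy and take values in the range given above. A *weak solution* consists of $u\in L^\infty(0,T;H^1\cap L^1)\cap L^2(0,T;H^2)$, with values in that range, and $j\in L^1(D\times(0,T);\mathbb R^d)$, such that:

* **(W1)** For all $t$ and all bounded Lipschitz $\phi$, $\ \int u(t)\phi(t)-\int u_0\phi(0)=\int_0^t\!\int(u\,\partial_t\phi+j\cdot\nabla\phi)$.
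* **(W2)** For a.e. $t$, $\ E^\Psi(u(t))+\int_0^t\mathcal D\le E^\Psi(u_0)$, where $\mathcal D=\int|j|^2/m(u)$.
* **(W3)** For a.e. $t$, the function $P=-\varepsilon m(u)\Delta u+\Pi(u)/\varepsilon$ satisfies $\nabla P=-j-\varepsilon\Delta u\,\nabla m(u)$ in distributions.

Condition (W3) is the Elliott–Garcke form of $j=-m\nabla\mu$. In (S1) and (S2), such solutions are constructed in [EG, Theorem 1]; in (S2) this requires $\log(u_0(1-u_0))\in L^1$. They inherit (W2) from their nondegenerate approximations, because $\int|j|^2/m=\sup_X\int(2j\cdot X-m|X|^2)$ is lower semicontinuous; compare [ADG]. In (H), the solutions constructed in [KL1, Section 3] have all these properties. Our proof uses only the definition.

Fix a smooth flow. Let $r$ be the signed distance to $\Gamma(t)$, negative in $\Omega(t)$, and put $\rho=\min(|r|,1)$. Choose $r_0\le\frac14$ so that $\{|r|\le4r_0\}\subset D$ is a tubular neighbourhood for all $t$, and write $\nu=\nabla r$ there. Fix a smooth even $\eta$ supported in $[-r_0,r_0]$, with $\eta(0)=1$ and $0\le\eta(s)\le(1-s^2)_+$. Define
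$$\xi=\eta(r)\nu,\qquad \psi(s)=\frac1\sigma\int_0^{\min(s,1)}\sqrt{2W},\qquad v=\psi(u),\qquad \mathcal E=\int_D(e+\sigma\,\xi\cdot\nabla v).$$
The functional $\mathcal E\ge0$ is the relative entropy of Fischer, Laux and Simon [FLS]. Integration by parts gives
$$E(u)-\sigma|\Gamma|=\mathcal E+\sigma\int(v-\chi)\nabla\cdot\xi.\tag{2}$$

Below, $p$ is a fixed smooth extension of $\sigma H$, specified in Lemma 5. In (H) it extends the pressure. Set $\vartheta=\theta|\log\varepsilon|$ in (S1) and $\vartheta=0$ otherwise, and let
$$\delta_0=\mathcal E(0)+\|u_0-\chi(0)\|_{L^1}^2,\qquad \mathrm{Err}=\operatorname*{ess\,sup}_{0<t<T}\big(\mathcal E+\|u-\chi\|_{L^1}^2\big)+\int_0^T\!\!\int\frac{|j+m\nabla p|^2}{m}.$$

**Theorem 1.** *Let $(\Omega(t))_{t\in[0,T]}$ be a smooth flow solving (1). There are $c,C,\alpha>0$, depending only on the model, $D$ and the flow, such that every weak solution with $\varepsilon+\vartheta+\delta_0\le c$ satisfies*
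$$\mathrm{Err}\le C\big(\delta_0+\varepsilon^2+\theta|\log\varepsilon|\big)\quad\text{in (S1)},\qquad\qquad \mathrm{Err}\le C(\delta_0+\varepsilon)^\alpha\quad\text{in (S2) and (H)}.$$

Since $|v-\chi|\le C|u-\chi|$, Theorem 1 and (2) give the following.

**Corollary 2.** *Suppose that $u_{\varepsilon,0}\to\chi(0)$ in $L^1$, that $E(u_{\varepsilon,0})\to\sigma|\Gamma(0)|$, and that $\vartheta\to0$. Then any corresponding weak solutions satisfy*
$$u_\varepsilon\to\chi\ \text{ in }L^\infty(0,T;L^1),\qquad E(u_\varepsilon)\to\sigma|\Gamma|\ \text{ in }L^\infty(0,T).$$
*In (H), also $j_\varepsilon\to-\chi\nabla p$ strongly in $L^1$.*

This covers both temperature regimes of [CEN]. It also proves the energy hypothesis of [KL1] on every time interval on which the Hele–Shaw flow is smooth. We make no claim past the first singular time, and $\alpha$ is not claimed to be optimal.

The standard data $u_0=q_0(-r/\varepsilon)$, with $q_0'=\sqrt{2W(q_0)}$ and $q_0(0)=\frac12$, have $\delta_0\le C\varepsilon^2$. In the obstacle model we then get $\|u-\chi\|_{L^1}\le C\varepsilon$. This rate is optimal, because by Cauchy–Schwarz
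$$\|u-\chi\|_{L^1}\ge\int2W(u)\ge \frac{\varepsilon\sigma^2}{2E(u)}\Big(\int|\nabla v|\Big)^2\ge c\varepsilon.$$

### 1.4 Method

We compare $j$ with a flux $J$ that transports the weak solution $u$ exactly along a smooth extension $B$ of the limit velocity. For surface diffusion, an antisymmetric potential for $B$ lets us concentrate $J$ in the transition layer of $u$, where the mobility lives.

All resulting errors are quadratic except one. Incompressibility forces $B$ to stretch the layer, and this produces a term linear in the equipartition defect. Such terms are familiar from Navier–Stokes/Allen–Cahn systems [AFM]. We control it in Section 5 by testing the definition of $\mu$ with nonlinear functions of both $u$ and $\mu$. The use of solenoidal velocity extensions with a chosen tangential part follows [KL2, KL3].

## 2. Preliminary estimates

Throughout, $\varepsilon+\vartheta+\delta_0$ is small. In (S1),
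$$0\le -s\log s-(1-s)\log(1-s)\le C|\log\varepsilon|\,W(s)+C\varepsilon,$$
so $0\le E-E^\Psi\le C\vartheta(E+1)$. Hence, in all three models, (2), (W1) and (W2) give
$$E(u(t))+\int_0^t\mathcal D\le E(u_0)+C\vartheta\le C,\qquad \int u+\int m(u)\le C.\tag{3}$$

Let $A(s)=\sqrt{2W(s)}$ on $[0,1]$ and $A(s)=0$ for $s>1$. Functions of $s$ are evaluated at $u$ when no argument is shown. Put $U=\{0<u<1\}$ and
$$a=\frac{A}{\sqrt\varepsilon},\quad z=\sqrt\varepsilon\,\nabla u,\quad y=z+a\xi,\quad y_0=a+\xi\cdot z,\quad \ell=e+a\,\xi\cdot z,\quad g=u-v.$$
Then $\sigma\nabla v=az$ and $\mathcal E=\int\ell$. In (S1) and (S2), $m=a^2$. We have $2e\ge|z|^2+a^2$, with equality on $U$. Directly from the definitions,
$$|y|^2\le2\ell,\qquad y_0^2\le2\ell,\qquad \rho^2e\le\ell,\qquad \sigma|\nabla v|\le e,\qquad v(1-v)\le C\varepsilon e,\tag{4}$$
$$A=\sqrt\varepsilon\,y_0-\varepsilon\,\xi\cdot\nabla u,\qquad a^2\le2\ell-2A\,\xi\cdot\nabla u.\tag{5}$$

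Let $\omega=\varepsilon^2$ in (S1), and $\omega=\varepsilon$ otherwise. With $\|f\|_*=\sup\{\int f\phi:|\phi|\le1,\ |\nabla\phi|\le1\}$, define
$$\mathcal N=\|u-\chi\|_*,\qquad \mathcal B=\int\rho\,|v-\chi|,\qquad \mathcal H=\mathcal E+\mathcal N^2+\omega+\vartheta.$$
These quantities are bounded by (3).

Let $K=D$ if $D$ is bounded. In (H), let $K$ be a fixed ball containing the unit neighbourhoods of all $\Omega(t)$ and of the supports of all the smooth fields used below.

Lemmas 3 and 4 use only the energy and mass bounds, so they also hold at $t=0$.

**Lemma 3.** *For $\phi\in C_c^1(K)$,*
$$\int_K(A+|g|)\le C(\varepsilon+\sqrt{\varepsilon\mathcal E}),\qquad \|g\|_{L^1}\le C(\sqrt\omega+\mathcal N),\qquad \Big|\int g\phi\Big|\le C\|\phi\|_{C^1}(\omega+\sqrt{\omega\mathcal E}).$$

*Proof.* For the first bound, integrate the identity in (5) and use $|g|\le C(A+\sqrt{\varepsilon\ell})$. In (S2) and (H) the other two bounds follow, since $\int_{D\setminus K}|g|\le C\int_{D\setminus K}u\le C\mathcal N$.

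In (S1), $|g|\le CA^2$, so $\|g\|_{L^1}\le C\varepsilon$. Let $k(s)=\int_0^s(s'-\psi(s'))/A(s')\,ds'$. By symmetry $k(1)=0$, so $|k|\le CA^2$. By (5),
$$g=\sqrt\varepsilon\,(g/A)\,y_0-\varepsilon\,\xi\cdot\nabla k(u).$$
The first term has $L^1$ norm at most $C\varepsilon\sqrt{\mathcal E}$. After integration by parts, the second contributes at most $C\varepsilon^2\|\phi\|_{C^1}$. ∎

**Lemma 4.** *For every $\delta>0$, $\ \mathcal B\le\delta\mathcal E+C_\delta(\mathcal N^2+\omega)$. Moreover, $\|u-\chi\|_{L^1}^2\le C\mathcal H$.*

*Proof.* Let $N=\|v-\chi\|_*$. Lemma 3 gives $N\le C(\mathcal N+\sqrt\omega)$. Testing with $\rho\operatorname{sgn}r$ gives $\mathcal B\le N$. By (4),
$$\int\rho\,v(1-v)\le C\varepsilon\int\rho e\le C\varepsilon\sqrt{\mathcal E}.\tag{6}$$
Let $r_1\in(0,r_0)$.

*Away from $\Gamma$.* The function $w=\rho^2|v-\chi|\in[0,1]$ satisfies $\|w\|_{W^{1,1}}\le C(\mathcal E+\mathcal B)$ and $\int w\le N$. By Hölder's and Sobolev's inequalities,
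$$\int w^2\le\|w\|_{d/(d-1)}\|w\|_d\le C(\mathcal E+\mathcal B)N^{1/d}.$$
Now use $|v-\chi|=|v-\chi|^2+v(1-v)$ and $N^{1/d}\le\tau+C_\tau N^2$ for $\tau\in(0,1)$. This gives
$$\int_{|r|\ge r_1}\rho|v-\chi|\le Cr_1^{-4}\tau(\mathcal E+\mathcal B)+C_{r_1,\tau}N^2+C\varepsilon\sqrt{\mathcal E}.\tag{7}$$

*Near $\Gamma$.* Restrict all functions to the normal segment $s\mapsto x+s\nu(x)$ through $x\in\Gamma$, and set
$$h(x)=\int_{-r_1}^{r_1}(v-\chi)\,ds,\qquad \bar\ell(x)=\int_{-r_0}^{r_0}\ell\,ds.$$
Then $|h|\le1$ and $\int_\Gamma\bar\ell\le C\mathcal E$. Expanding $h^2$ gives the identity
$$\int_{-r_1}^{r_1}|s|\,|v-\chi|\,ds=\frac{h^2}2+\iint_{-r_1<s'<s<r_1}(1-v(s'))\,v(s)\,ds'ds.$$
The last integrand is at most
$$\min\{v(1-v)(s),\,v(1-v)(s')\}+(v(s)-v(s'))_+.$$
Where $\partial_sv>0$ we have $\ell\ge e\ge\sigma\partial_sv$, so $(v(s)-v(s'))_+\le\bar\ell/\sigma$. Bound the minimum by its entry at the point of larger modulus. With (6), we obtain
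$$\int_{|r|<r_1}\rho|v-\chi|\le C\|h\|_{L^2(\Gamma)}^2+Cr_1^2\mathcal E+C\varepsilon\sqrt{\mathcal E}.\tag{8}$$

It remains to bound $h$. On each segment,
$$\int_{-r_0}^{r_0}e\,ds=\bar\ell+\sigma\int\eta'v\,ds\le\bar\ell+C.$$
The tangential part of $\sigma\nabla v$ equals that of $ay$. Therefore $|\nabla_\Gamma h|\le C(\bar\ell^{1/2}+\bar\ell)$.

For $\phi\in C^1(\Gamma)$ we can write $\int_\Gamma h\phi=\int_{|r|<r_1}(v-\chi)\tilde\phi$ with $\|\tilde\phi\|_{C^1}\le C\|\phi\|_{C^1}$. The indicator of $\{|r|<r_1\}$ differs from the Lipschitz function $(1-|r|/r_1)_+$ by at most $\rho/r_1$. Since $\mathcal B\le N$, it follows that $|\int_\Gamma h\phi|\le C_{r_1}N\|\phi\|_{C^1}$.

The heat semigroup of $\Gamma$ satisfies $\|\nabla e^{s\Delta}h\|_q\le Cs^{-1/2}\|h\|_q$ for $q=2,\infty$ and $s\le1$. It also satisfies $\|e^{\tau\Delta}h\|_{C^1}\le C_\tau\|h\|_2$. These standard bounds are uniform along the smooth flow. Hence
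$$\|h\|_2^2=\int_\Gamma h\,e^{\tau\Delta}h+\int_0^\tau\!\!\int_\Gamma\nabla h\cdot\nabla e^{s\Delta}h\,ds\le C_{r_1,\tau}N\|h\|_2+C\sqrt\tau\,\big(\sqrt{\mathcal E}\,\|h\|_2+\mathcal E\big).$$
Thus $\|h\|_2^2\le C\sqrt\tau\,\mathcal E+C_{r_1,\tau}N^2$. Insert this into (8) and add (7). Choosing first $r_1$ and then $\tau$ small proves the first claim.

Finally, $\|v-\chi\|_{L^1}\le Cs+\mathcal B/s$ for $0<s\le1$, so $\|v-\chi\|_{L^1}^2\le C\mathcal B$. Lemma 3 then gives the second claim. ∎

### The chemical potential

Fix a time at which $u\in H^2$, $\mathcal D<\infty$, and (3) and (W3) hold. On $U$ define
$$\mu=-\varepsilon\Delta u+\Psi'(u)/\varepsilon,\qquad \nabla\mu:=-j/m.$$
We will use the following fact.

**(C)** *If $\gamma\in C_c^1(0,1)$, $G\in C^1(\mathbb R)$, and $G,G'$ are bounded, then $\gamma(u)G(\mu)\in H^1_{\rm loc}$, and its gradient is given by the chain rule.*

Indeed, (W3) gives $P\in W^{1,1}_{\rm loc}$, and $P$ is locally square integrable on $U$. On $U$ we have $\mu=P/m+\varepsilon^{-1}(\Psi'-\Pi/m)$. For $\tilde\gamma\in C_c^\infty(0,1)$, the product rule and (W3) therefore give
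$$\nabla(\tilde\gamma(u)\mu)=\mu\nabla\tilde\gamma(u)-\tilde\gamma(u)\,j/m\in L^1_{\rm loc}.$$
Take $\tilde\gamma=1$ near $\operatorname{supp}\gamma$ and differentiate $\gamma(u)G(\tilde\gamma(u)\mu)$. This proves (C).

We also fix cutoffs $\gamma_n\in C_c^\infty((0,1);[0,1])$. They equal $1$ on $[\frac1n,1-\frac1n]$, are monotone on each side of $\frac12$, and satisfy $s(1-s)|\gamma_n'|\le C$. Recall that $\nabla u=0$ a.e. on $\{u=0\}\cup\{u=1\}$.

## 3. The comparison flux

**Lemma 5.** *There are $p,b,B$, smooth on $D\times[0,T]$ and compactly supported in space, such that $\nabla\cdot B=0$ on $\{r\le2r_0\}$ and*
$$p=\sigma H,\qquad B\cdot\nu=V,\qquad \nu\cdot\partial_\nu B=b\qquad\text{on }\Gamma.$$
*In (H), $p$ extends the pressure and $B=-\nabla p$ in $\Omega$.*

*In (S1) and (S2), $b\ge0$ and $B_k=\sum_i\partial_i\mathsf M_{ik}$, where $\mathsf M$ is a smooth, compactly supported, antisymmetric matrix field with $\mathsf M\nu=\sigma\nabla p$ on $\Gamma$. In particular, $\nabla\cdot B=0$ everywhere.*

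*Proof.* Let $\eta_1\in C_c^\infty((-3r_0,3r_0);[0,1])$ equal $1$ on $[-2r_0,2r_0]$. Extend functions on $\Gamma$ constantly along normals. Once $B$ is constructed, put $b=\eta_1(r)\,(\nu\cdot\partial_\nu B)|_\Gamma$.

In (H), extend $p$ smoothly with compact support. Along normals, solve $\partial_\nu\varphi+\varphi\Delta r=\Delta p$ with $\varphi|_\Gamma=0$. Then $\varphi=0$ for $r\le0$, and $B=-\nabla p+\eta_1(r)\varphi\nu$ has the required properties.

In (S1) and (S2), let $\tau$ be a tangent field on $\Gamma$, and put
$$p=\eta_1(r)\sigma H,\qquad w=\eta_1(r)(\sigma^2\nabla H+r\tau),\qquad \mathsf M=w\otimes\nu-\nu\otimes w.$$
Since $w\cdot\nu=0$, we have $\mathsf M\nu=w$ and $B\cdot\nu=\nabla\cdot w$. On $\Gamma$ these equal $\sigma\nabla p$ and $\sigma^2\Delta_\Gamma H=V$.

The field $\tau$ contributes $-\tau$ to $B|_\Gamma$, so we may prescribe the tangential part of $B|_\Gamma$. Choose it to be $\nabla_\Gamma\varphi$, where $\Delta_\Gamma\varphi=\langle HV\rangle-HV$ and $\langle\cdot\rangle$ is the mean over each component of $\Gamma$. Then, on $\Gamma$,
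$$b=-\nabla_\Gamma\cdot B=-\langle HV\rangle=\sigma^2\langle|\nabla_\Gamma H|^2\rangle\ge0.\qquad∎$$

Define the comparison flux by
$$J=\mathsf M\nabla v+gB\quad\text{in (S1), (S2)},\qquad\qquad J=uB\quad\text{in (H)}.$$
It vanishes a.e. where $m=0$. Antisymmetry gives $\nabla\cdot(\mathsf M\nabla f)=B\cdot\nabla f$ for $f\in H^1$. So in every model
$$\int J\cdot\nabla\phi=\int uB\cdot\nabla\phi\qquad\text{for all Lipschitz }\phi.\tag{9}$$
Write $\beta(X,Y)=X\cdot(Y\cdot\nabla)B$, and
$$\mathcal D_1=\int\frac{|j-J|^2}m,\qquad \mathcal D_2=\int\frac{|j+m\nabla p|^2}m.$$

**Lemma 6.** *There is $c_1>0$ such that, for a.e. time (with $\mathcal N\le c_1$ in case (H)),*
$$\int\frac{|J+m\nabla p|^2}m\le C\mathcal H,\qquad\quad \Big|\int\frac{j\cdot J}m-\int\beta(z,z)\Big|\le C\mathcal H+\frac14\mathcal D_1.$$

*Proof for (S1) and (S2).* We have
$$J+m\nabla p=\sigma^{-1}a\,\mathsf My+a^2(\nabla p-\sigma^{-1}\mathsf M\xi)+gB.$$
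The bracket is $O(\rho)$. Also $g^2/a^2\le C\varepsilon^2a^2$ in (S1), and $g^2/a^2\le C\varepsilon$ in (S2). The first bound now follows from (4). In particular, $\int|J|^2/m<\infty$.

Next, $\nabla\cdot(\gamma_n(u)J)=h_n(u)B\cdot\nabla u$, where $h_n(s)=\gamma_n(s)+(s-\psi(s))\gamma_n'(s)$. The $h_n$ are uniformly bounded and tend to $1$ on $(0,1)$. Using (C), test this identity with $\tilde\gamma(u)\,k\tanh(\mu/k)$, where $\tilde\gamma=1$ near $\operatorname{supp}\gamma_n$. Letting $k\to\infty$ gives
$$\int\gamma_n\frac{j\cdot J}m=\int\mu\,h_n B\cdot\nabla u=-\varepsilon\int h_n\,\Delta u\,B\cdot\nabla u.$$
The potential term drops out because $\nabla\cdot B=0$. By dominated convergence and integration by parts,
$$\int\frac{j\cdot J}m=-\varepsilon\int\Delta u\,B\cdot\nabla u=\int\beta(z,z).$$

*Proof for (H).* By Lemmas 3 and 4,
$$\int_{K\setminus\Omega}u\rho^2\le\mathcal B+\int_K|g|\le C\mathcal H.\tag{10}$$
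This gives the first bound, because $B+\nabla p$ vanishes on $\Omega$ and is $O(\rho)$.

Condition (W3) reads $\nabla P=\nabla\cdot S-j$, with $S=\frac12|z|^2I-z\otimes z$. Hence
$$\int j\cdot B=\int\beta(z,z)+\int\big(P-\tfrac12|z|^2\big)\nabla\cdot B.$$
We must estimate the last term, since $B$ cannot in general be solenoidal when $\Omega$ has holes.

Cover $\operatorname{supp}\nabla\cdot B$ by boundedly many balls $Q$ of radius $r_0/4$ centred in it. Their concentric triples $3Q$ lie in $K\cap\{r>r_0\}$. By (4) and (10),
$$M:=\int_{3Q}(e+|j|)\le C\big(\mathcal H+\sqrt{\mathcal H\mathcal D_1}\big).$$
By a partition of unity, it suffices to prove
$$\Big|\int P\phi\Big|\le C\|\phi\|_{C^1}M\qquad\text{for }\phi\in C_c^\infty(Q).\tag{11}$$

Let $P_1=\Delta^{-1}\nabla\cdot\big(\nabla\cdot(S\mathbf 1_{3Q})-j\mathbf 1_{3Q}\big)$, where $\Delta^{-1}$ is the Newtonian potential. This distribution satisfies (11) for all $\phi\in C_c^\infty(3Q)$. The difference $P-P_1$ is harmonic in $3Q$. Testing its gradient against radial bump functions gives $|\nabla(P-P_1)|\le CM$ on $2Q$. So $P=P_1+c_0+O(M)$ on $2Q$ for a constant $c_0$. It remains to show $|c_0|\le CM$.

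Let a subscript $\varepsilon$ denote mollification at scale $\varepsilon$, and let $[f](x)$ be the mean of $f$ over the $\varepsilon$-ball about $x$. The weak $(1,1)$ Calderón–Zygmund estimate gives $\|(P_1)_\varepsilon\|_{L^{1,\infty}(Q)}\le CM$. Furthermore,
$$P=-\varepsilon\nabla\cdot(u\nabla u)+|z|^2+\Pi/\varepsilon,\qquad u^2+|\Pi|\le C(W+\mathbf 1_{u>1/2}).$$
Therefore $|P_\varepsilon|\le C[e+\varepsilon^{-1}\mathbf 1_{u>1/2}]$.

Since $\psi(\frac12)=\frac12$, at points where $[v]\le\frac14$ Poincaré's inequality gives $\varepsilon^{-1}[\mathbf 1_{u>1/2}]\le C[|\nabla v|]\le C[e]$. As $\int_{3Q}v\le C\mathcal N$, these points fill at least half of $Q$ if $c_1$ is small. By Chebyshev's inequality, one of them satisfies $|P_\varepsilon|+|(P_1)_\varepsilon|\le CM$. Thus $|c_0|\le CM$, and (11) follows. ∎

## 4. The relative energy inequality

Define
$$\mathcal F=E(u)-\sigma|\Gamma|-\int p\,(u-\chi),\qquad q=p-\sigma\nabla\cdot\xi.$$
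The function $q$ vanishes on $\Gamma$, so $|q|\le C\rho$. By (2), $\mathcal F=\mathcal E-\int q(v-\chi)-\int pg$. Lemmas 3 and 4 give
$$|\mathcal F-\mathcal E|\le\tfrac12\mathcal E+C(\mathcal N^2+\omega).\tag{12}$$

For time-independent bounded Lipschitz $\phi$, (W1), (9) and Lemma 5 give
$$\frac d{dt}\int(u-\chi)\phi=\int(j-J)\cdot\nabla\phi+\int(u-\chi)B\cdot\nabla\phi.$$
So $\mathcal N$ is absolutely continuous. By (3) and Lemma 4,
$$|\mathcal N'|\le C\big(\sqrt{\mathcal D_1}+\sqrt{\mathcal H}\big).\tag{13}$$
In (H), let $T^*\le T$ be maximal such that $\mathcal N\le c_1$ on $[0,T^*]$. In the other models let $T^*=T$.

**Proposition 7.** *Let $\mathcal X=-\int_Ub\,z\cdot y$. For a.e. $t<T^*$,*
$$\mathcal H(t)+\int_0^t\mathcal D_2\le C(\delta_0+\omega+\vartheta)+C\int_0^t(\mathcal H+\mathcal X_+).\tag{14}$$

*Proof.* Since $p=\sigma H$ on $\Gamma$, we have $\frac d{dt}\big(\sigma|\Gamma|-\int p\chi\big)=-\int\chi\,\partial_tp$. Thus (3) and (W1) give
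$$\mathcal F(t)\le\mathcal F(0)+C\vartheta-\int_0^t\!\!\int\Big(\frac{|j|^2}m+j\cdot\nabla p+(u-\chi)\partial_tp\Big).$$
We use the algebraic identity
$$\frac{|j|^2}m+j\cdot\nabla p=\frac{|j-J|^2+|j+m\nabla p|^2-|J+m\nabla p|^2}{2m}+\frac{j\cdot J}m+J\cdot\nabla p.$$
Let $D_t=\partial_t+B\cdot\nabla$. By (9) and Lemma 6,
$$\mathcal F(t)+\frac14\int_0^t(\mathcal D_1+\mathcal D_2)\le\mathcal F(0)+C\vartheta+\int_0^t(C\mathcal H+\mathcal R),\tag{15}$$
where
$$\mathcal R=-\int\beta(z,z)-\int uD_tp+\int\chi\,\partial_tp.$$

We have $\int\chi\,\partial_t\nabla\cdot\xi=\int_\Gamma\nu\cdot\partial_t\xi=0$ and $\int\chi B\cdot\nabla q=\int_\Gamma qV=0$. Hence
$$\mathcal R=-\int gD_tp-\int(v-\chi)D_tq-\int\big(\beta(z,z)+\sigma vD_t\nabla\cdot\xi\big).$$
The derivative $D_t$ is tangent to the moving interface, so $D_tq$ and $D_tr$ vanish on $\Gamma$. By Lemmas 3 and 4, the first two integrals are therefore $O(\mathcal H)$.

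Since $\nabla\cdot B=0$ near $\operatorname{supp}\xi$, we have $D_t\nabla\cdot\xi=\nabla\cdot(D_t\xi-(\xi\cdot\nabla)B)$. Put $R_k=D_t\xi_k+\sum_i\xi_i\partial_kB_i$. After integration by parts, the last term of $\mathcal R$ is the integral of
$$-\beta(z,z)+az\cdot\big(D_t\xi-(\xi\cdot\nabla)B\big)=-\beta(y,y)-\tfrac12a^2D_t|\xi|^2+a\,y\cdot R.$$
Here $D_t|\xi|^2=2\eta\eta'D_tr=O(\rho^2)$. Also $R=\eta'(D_tr)\nu+\eta\nabla D_tr$. On $\Gamma$ this vector is normal and $R\cdot\nu=b$, so $R=b\xi+O(\rho)$.

By (4), the integrand equals $b\,a\xi\cdot y+O(\ell)$. Since $a\xi=y-z$, and $a=0$ off $U$, we conclude that $\mathcal R\le C\mathcal H+\mathcal X$.

Finally, for any fixed $C_*$, (13) gives $C_*(\mathcal N^2)'\le\frac14\mathcal D_1+C\mathcal H$. Integrate this and add it to (15). For large $C_*$, (12) yields (14). ∎

## 5. The stretching term

Cauchy–Schwarz gives only $|\mathcal X|\le C\sqrt{\mathcal E}$, which does not suffice in (14). We now improve this bound using the dissipation. In this section time is fixed and integrals are over $U$.

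Let $\mu_0=-\varepsilon\Delta u+W'(u)/\varepsilon$. Let $F=\phi(x)G(\mu)$, with $\phi\in C_c^1(D)$ and $G$ as in (C). For $\zeta\in C_c^1(0,1)$,
$$\int\mu_0A\zeta F=\int F\big(2A'\zeta\,\ell+A\zeta'\,z\cdot y+A^2\zeta\,\nabla\cdot\xi\big)+\varepsilon\int a\zeta\,y\cdot\nabla F.\tag{16}$$
To see this, integrate the Laplacian by parts, use $W'=AA'$, and add $0=\int\nabla\cdot(A^2\zeta F\xi)$.

### 5.1 The quartic potential

**Lemma 8.** *In (S2) and (H), let $\mathcal S=\mathcal E+\varepsilon(1+\mathcal D)$. For $0<\delta\le\frac14$,*
$$|\mathcal X|\le C|\log\delta|\,\mathcal S+C\delta^2.$$

*Proof.* Here $\mu_0=\mu$, and $A'$ and $A\gamma_n'$ are uniformly bounded. So (16) extends to $\zeta\in C^1[0,1]$ by dominated convergence. Also $\int A^2|\nabla\mu|^2\le\mathcal D$.

Take $\zeta=1$ and $F=\phi\tanh\mu$, where $0\le\phi\in C_c^1(K)$ equals $1$ on $\operatorname{supp}b$. This gives
$$\int\phi A\,\mu\tanh\mu\le C\big(\mathcal E+\varepsilon+\sqrt{\varepsilon\mathcal E\mathcal D}\big)\le C\mathcal S.$$
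Since $|\mu|\le\mu\tanh\mu+1$, Lemma 3 yields $\int\phi A|\mu|\le C\mathcal S$.

Let $\gamma$ be a cutoff equal to $1$ on $[\delta,1-\delta]$ and supported in $[\delta/2,1-\delta/2]$. Apply (16) with $F=b$ and $\zeta(s)=\int_{1/2}^s\gamma/A$. As $|\zeta|\le C|\log\delta|$, we get
$$\Big|\int b\gamma\,z\cdot y\Big|\le C|\log\delta|\,\mathcal S.$$

For the remaining part, use $|z||y|\le C\ell+a^2$. The function $k(s)=\int_0^s(1-\gamma)A$ is $O(\delta^2)$. By (5),
$$\int(1-\gamma)a^2\le2\mathcal E+2\int_Dk(u)\nabla\cdot\xi\le2\mathcal E+C\delta^2.\qquad∎$$

### 5.2 The logarithmic and obstacle potentials

Now $A'$ is unbounded. The sign $b\ge0$ arranged in Lemma 5 makes the singular term in (16) favourable.

**Lemma 9.** *In (S1), $\ \mathcal X\le C\mathcal S$, where $\mathcal S=\mathcal E+\varepsilon^2(1+\mathcal D)+\vartheta$.*

*Proof.* Put $\lambda=\varepsilon\mu$ and $L=\log\frac u{1-u}$. Then $\varepsilon\mu_0=\lambda-\theta L$ and $\mathcal D=\int a^2|\nabla\mu|^2$.

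We use multipliers $F=\phi\,G(\lambda)$, with the $C^1$ norms of $\phi$ and $G$ bounded independently of $\varepsilon$. For these,
$$\varepsilon\int a|y||\nabla F|\le C\varepsilon\sqrt{\mathcal E}\,(1+\sqrt{\mathcal D})\le C\mathcal S.\tag{17}$$
Moreover, if $f\in C[0,1]$ and $\int_0^1f=0$, then
$$\Big|\int Ff(u)\,\xi\cdot\nabla u\Big|\le C\varepsilon\int a^2|G(\lambda)|+C\varepsilon^2\sqrt{\mathcal D}.\tag{18}$$
Indeed, $k(s)=\int_0^sf$ satisfies $|k|\le CA^2=C\varepsilon a^2$. Approximating $k$ by $k\gamma_n$ shows that the integral in (18) equals $-\int k(u)\nabla\cdot(F\xi)$, and the bound follows.

**Step 1. We show that $\Lambda:=\int a^2\tanh^2\lambda\le C\mathcal S$.**

Fix $\zeta=\zeta_0^2$ with $\zeta_0\in C_c^\infty(0,1)$ and $\int_0^1A\zeta=\sigma$. Let $\phi$ be a cutoff equal to $1$ on $\operatorname{supp}\xi$, and put $X=\int\phi\,\zeta a^2\tanh^2\lambda$.

Apply (16) with $F=\phi\tanh\lambda$. Its left side is at least $X-C\theta$, because $A\le1$ and $A\zeta|L|\le CA^2$. On the right side use (17), $|\zeta'|\le C\sqrt\zeta$, and $|z|\le|y|+a$. We obtain
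$$X\le C\mathcal S+C\sqrt{X\mathcal E}+C\varepsilon\sqrt X,$$
and so $X\le C\mathcal S$.

Now use (5), followed by (18) with $f=A(1-\zeta)$ and $G=\tanh^2$:
$$\Lambda\le2\mathcal E-2\int\tanh^2\!\lambda\;A\,\xi\cdot\nabla u\le2\mathcal E+2\int\phi\,\zeta\,a|z|\tanh^2\lambda+C\varepsilon\Lambda+C\varepsilon^2\sqrt{\mathcal D}.$$
Since $a|z|\le2a^2+\ell$, the last integral is at most $C(X+\mathcal E)$. Absorbing $C\varepsilon\Lambda$ proves Step 1.

**Step 2. We test with a dilation of the transition profile.**

Fix $G\in C_c^1((-\frac1{10},\frac1{10});[0,1])$ equal to $1$ near $0$, and let $F=b\,G(\lambda)\ge0$. Since $1-G\le C|\tanh|$, Step 1 gives
$$\int(b-F)|z||y|\le C(\mathcal E+\Lambda)\le C\mathcal S.$$
It therefore suffices to bound $-\int Fz\cdot y$ from above.

Let $Z=\arcsin(2u-1)$ and $\kappa=Z\tan Z\ge0$. Then
$$A=\tfrac12\cos Z,\qquad AZ'=1,\qquad A'Z=-\kappa,\qquad Z^2\le\pi A\kappa,\qquad A^{-1}\le2(1+\kappa).$$

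Apply (16) with $\zeta=\gamma_nZ$. The derivative of the cutoff contributes
$$\int FAZ\gamma_n'\,|z|^2+\int FA^2Z\gamma_n'\,\xi\cdot\nabla u$$
to the right side. The first integral is nonpositive, because $Z\gamma_n'\le0$. The second tends to zero by dominated convergence. The function $F\mu_0A$ is bounded. So Fatou's lemma and (17) give
$$\int F(2\kappa\ell-z\cdot y)\le-\frac1\varepsilon\int F\lambda AZ+\frac\theta\varepsilon\int FLAZ+\int FA^2Z\,\nabla\cdot\xi+C\mathcal S.\tag{19}$$
In particular, $\int F\kappa\ell<\infty$. We estimate the three integrals on the right in turn.

By (5), the first equals
$$-\varepsilon^{-1/2}\int F\lambda Zy_0+\int F\lambda Z\,\xi\cdot\nabla u.$$
Since $\int_0^1Z=0$, (18) bounds the second summand by $C\varepsilon\sqrt\Lambda+C\varepsilon^2\sqrt{\mathcal D}\le C\mathcal S$. For the first summand, Young's inequality gives
$$\varepsilon^{-1/2}|\lambda Zy_0|\le\kappa\ell+\frac{\pi\lambda^2A}{2\varepsilon}.$$

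For the second integral in (19), use $|L|\le\log A^{-2}$ and distinguish $A\ge\varepsilon^2$ from $A<\varepsilon^2$. This gives
$$\frac\theta\varepsilon|LAZ|\le2\pi\vartheta\frac A\varepsilon+C\theta.$$

For the third, write $A^2Z=\varepsilon aZy_0-\varepsilon AZ\,\xi\cdot\nabla u$ and apply (18) with $f=AZ$. This bounds it by $C\mathcal S$.

Altogether,
$$\int F(\kappa\ell-z\cdot y)\le C\mathcal S+2\pi\int F(\lambda^2+\vartheta)\frac A\varepsilon.\tag{20}$$

**Step 3. We absorb the last term.**

By (5) and Young's inequality, $\frac A\varepsilon\le\frac A{2\varepsilon}+\frac{y_0^2}{2A}-\xi\cdot\nabla u$. Hence
$$\frac A\varepsilon\le4(1+\kappa)\ell-2\,\xi\cdot\nabla u.$$
We may assume $\vartheta\le\frac1{100}$. Then $8\pi(\lambda^2+\vartheta)\le1$ wherever $F\ne0$, so the term containing $\kappa\ell$ is absorbed by the left side of (20). We are left with
$$-\int Fz\cdot y\le C\mathcal S-4\pi\int F(\lambda^2+\vartheta)\,\xi\cdot\nabla u.$$
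By (18) with $f=1-A/\sigma$, the last integral differs by at most $C\mathcal S$ from
$$\sigma^{-1}\int F(\lambda^2+\vartheta)\,a\,\xi\cdot z.$$
This has modulus at most $C(\Lambda+\mathcal E+\vartheta)\le C\mathcal S$. ∎

## 6. Proof of Theorem 1

In (S1), insert Lemma 9 into (14) and use $\int_0^T\mathcal D\le C$. This gives
$$\mathcal H(t)+\int_0^t\mathcal D_2\le C(\delta_0+\varepsilon^2+\vartheta)+C\int_0^t\mathcal H.$$
Gronwall's lemma and Lemma 4 prove the claim.

In (S2) and (H), use (3) to fix $C_0$ such that $h=\mathcal H/C_0\le\frac14$. Apply Lemma 8 with $\delta=h(t)\ge\varepsilon/C_0$. For a.e. $t<T^*$, (14) becomes
$$h(t)+\frac1{C_0}\int_0^t\mathcal D_2\le h_0+C\int_0^th\,|\log h|,\qquad h_0=C(\delta_0+\varepsilon|\log\varepsilon|).$$
The function $s|\log s|$ is increasing for $0<s\le\frac14$. For small $h_0$, comparison with the equation $s'=Cs|\log s|$ therefore gives
$$h(t)\le h_0^{\exp(-Ct)}.$$

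In (H), this bound and the continuity of $\mathcal N$ imply $\mathcal N\le c_1/2$ on $[0,T^*]$ when $c$ is small. Hence $T^*=T$.

Inserting the bound on $h$ into the integral inequality controls $\int_0^T\mathcal D_2$. With Lemma 4, we obtain $\mathrm{Err}\le C(\delta_0+\varepsilon)^\alpha$ for $\alpha=\frac12\exp(-CT)$. ∎

## References

[ABC] N. Alikakos, P. Bates, X. Chen, *Convergence of the Cahn–Hilliard equation to the Hele-Shaw model*, Arch. Rational Mech. Anal. 128 (1994).

[ADG] H. Abels, D. Depner, H. Garcke, *On an incompressible Navier–Stokes/Cahn–Hilliard system with degenerate mobility*, Ann. Inst. H. Poincaré Anal. Non Linéaire 30 (2013).

[AFM] H. Abels, J. Fischer, M. Moser, *Approximation of classical two-phase flows of viscous incompressible fluids by a Navier–Stokes/Allen–Cahn system*, Arch. Ration. Mech. Anal. 248 (2024).

[CEN] J. W. Cahn, C. M. Elliott, A. Novick-Cohen, *The Cahn–Hilliard equation with a concentration dependent mobility: motion by minus the Laplacian of the mean curvature*, European J. Appl. Math. 7 (1996).

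[CGR] M. Conti, A. Giorgini, G. Ricchi, *Global weak solutions to the Cahn–Hilliard equation with degenerate mobility and singular diffusion*, arXiv:2608.06371.

[Ch] X. Chen, *Global asymptotic limit of solutions of the Cahn–Hilliard equation*, J. Differential Geom. 44 (1996).

[EG] C. M. Elliott, H. Garcke, *On the Cahn–Hilliard equation with degenerate mobility*, SIAM J. Math. Anal. 27 (1996).

[EMS] J. Escher, U. Mayer, G. Simonett, *The surface diffusion flow for immersed hypersurfaces*, SIAM J. Math. Anal. 29 (1998).

[EP] C. Elbar, A. Poiatti, *Weak solutions and sharp interface limit of the anisotropic Cahn–Hilliard equation with disparate mobility and inhomogeneous potential*, arXiv:2502.11849.

[ES] J. Escher, G. Simonett, *Classical solutions for Hele-Shaw models with surface tension*, Adv. Differential Equations 2 (1997).

[FHLS] J. Fischer, S. Hensel, T. Laux, T. Simon, *A weak-strong uniqueness principle for the Mullins–Sekerka equation*, arXiv:2404.02682.

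[FLS] J. Fischer, T. Laux, T. Simon, *Convergence rates of the Allen–Cahn equation to mean curvature flow: a short proof based on relative entropies*, SIAM J. Math. Anal. 52 (2020).

[Gl] K. Glasner, *A diffuse interface approach to Hele-Shaw flow*, Nonlinearity 16 (2003).

[JM] J. Jang, A. Mellet, *Cell-cell adhesion and multiphase Hele-Shaw problem as the singular limit of a Keller–Segel system*, arXiv:2606.10205.

[KL1] M. Kroemer, T. Laux, *The Hele–Shaw flow as the sharp interface limit of the Cahn–Hilliard equation with disparate mobilities*, arXiv:2111.14505.

[KL2] M. Kroemer, T. Laux, *A uniqueness and stability principle for surface diffusion*, arXiv:2212.12487.

[KL3] M. Kroemer, T. Laux, *Quantitative convergence of the nonlocal Allen–Cahn equation to volume-preserving mean curvature flow*, arXiv preprint (2023).

[LMS] A. A. Lee, A. Münch, E. Süli, *Sharp interface limits of the Cahn–Hilliard equation with degenerate mobility*, arXiv:1507.02410.
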